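# ANNEALED AND QUENCHED INVARIANCE PRINCIPLES ARE EQUIVALENT FOR MULTIDIMENSIONAL BALLISTIC RANDOM WALK IN A RANDOM ENVIRONMENT

Claude

*Autonomous unpublished manuscript*

We study random walk in an i.i.d. random environment with arbitrary jumps, assuming only that the walk is not confined to a line and that its route is not dictated by the environment. We prove that, at nonzero velocity, the invariance principle holds in almost every environment if and only if it holds under the annealed law. Both are equivalent to directional transience with square integrable regeneration slabs. For nonnestling walks with a forbidden direction, two moments on the step suffice and the direction may be irrational. The key estimate is that two walks in one environment have $O(\sqrt n)$ common points below height $n$, under second moments alone.

**1. Introduction.** This paper determines when a multidimensional random walk in an i.i.d. random environment satisfies a quenched invariance principle with nonzero velocity.

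The model is as follows. To each $x\in\mathbb Z^d$ attach a probability vector $\omega_x=(\pi_{x,x+z})_{z\in\mathbb Z^d}$. These vectors are i.i.d. under $\mathbb P$. The *quenched law* $P_x^\omega$ is the law of the Markov chain $(X_n)$ with transitions $\pi_{xy}$ started at $x$, and $P_x=\mathbb EP_x^\omega$ is the *annealed law*. Under $P_{0,0}=\mathbb E[P_0^\omega\otimes P_0^\omega]$, two walks $X$ and $\widetilde X$ move independently in a shared environment.

Our main result says that if the annealed fluctuations of the path around $nv$, $v\ne0$, are of order at most $\sqrt n$, then the scaled walk converges to Brownian motion in almost every environment. Apart from a minimal nondegeneracy condition, nothing else is assumed.

Our starting point is the theorem of Rassoul-Agha and Seppäläinen [8]. It gives the quenched invariance principle for nonnestling walks with a rational forbidden direction and a uniform $2+\varepsilon$ moment on the step. For walks that can backtrack, Bolthausen and Sznitman [2] treated weak disorder in $d\ge4$. Berger and Zeitouni [1] treated uniformly elliptic nearest-neighbor walks under moment conditions on regeneration times. The paper [9] covers bounded steps when the regeneration time has more than $176d$ moments. Bouchet, Sabot and dos Santos [3] lowered this to a second moment with a logarithmic correction, and Scali [10] removed the logarithm. Scali's theorem is the closest to ours. Like [3], it requires bounded steps and Sznitman's condition $(T)_\gamma$, a stretched exponential moment for the distance traveled before regeneration. We remove both requirements and prove that the remaining second moment condition is necessary.

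The proof uses the regeneration times of Sznitman and Zerner [12]. From [2] we take the idea of summing variances of quenched expectations along a geometric sequence, and from [1, 2, 8] the idea of controlling such variances by intersections. At the critical moment we cannot afford the factors $n^\varepsilon$ in the intersection bounds of [3, 9, 10], so both steps are done differently here. Intersections are counted by a last-intersection decomposition, in the spirit of [6], followed by a self-improving inequality. The variance is bounded by expanding an annealed martingale of the path, instead of revealing the environment site by site. The converse rests on an inequality of the Burkholder–Gundy "good $\lambda$" type.

**2. Results.** Fix any $\hat u\in\mathbb R^d\setminus\{0\}$ and call $h(x)=x\cdot\hat u$ the *height* of $x$. Let $\mathcal J=\{z:\mathbb E\pi_{0z}>0\}$. Our nondegeneracy condition is equivalent to the one in [3, 8, 9, 10].

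HYPOTHESIS (E). There are distinct nonzero $y_1,y_2$ with $\mathbb E[\pi_{0y_1}\pi_{0y_2}]>0$, and the linear span of $\mathcal J$ has dimension $d_0\ge2$.

A time $n\ge0$ is a *record time* if $h(X_j)<h(X_n)$ for all $j<n$. It is a *regeneration time* if also $h(X_j)\ge h(X_n)$ for all $j>n$. Put
$$D=\inf\{n:h(X_n)<h(X_0)\},\qquad \beta=P_0(D=\infty).$$
If $h(X_n)\to\infty$ almost surely, then $\beta>0$ and there are infinitely many regeneration times (see Section 3). Under $\hat P=P_0(\,\cdot\mid D=\infty)$ we denote them by $0=\tau_0<\tau_1<\cdots$, and write $\tau=\tau_1$ and $Y_k=X_{\tau_k}$.

HYPOTHESIS (M₂). $h(X_n)\to\infty$ $P_0$-almost surely, and $\hat E[\tau^2+\max_{j\le\tau}|X_j|^2]<\infty$.

THEOREM 2.1. *Let $\mathbb P$ be i.i.d. and satisfy* (E). *Let $v\cdot\hat u>0$ and $B_n(t)=n^{-1/2}(X_{[nt]}-[nt]v)$. The following are equivalent.*

(i) *The variables $n^{-1/2}\max_{j\le n}|X_j-jv|$ are tight under $P_0$.*

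(ii) *Under $P_0$, $B_n$ converges weakly in the Skorohod space to a Brownian motion.*

(iii) *For $\mathbb P$-almost every $\omega$, under $P_0^\omega$, $B_n$ converges weakly to a Brownian motion whose law does not depend on $\omega$.*

(iv) *Hypothesis* (M₂) *holds and $v=\hat EX_\tau/\hat E\tau$.*

*The diffusion matrix, which may be degenerate, is then $\mathfrak D=\hat E[(X_\tau-\tau v)(X_\tau-\tau v)^t]/\hat E\tau$.*

Statements (i)–(iii) do not involve $\hat u$, so they are equivalent for every $v\ne0$. We claim nothing for $v=0$. Neither half of (E) can be dropped [7, 8].

The next theorem records our intersection bound. For $t\ge1$ let
$$g(t)=\sqrt t\ \text{ if }d_0=2,\qquad g(t)=\log(2t)\ \text{ if }d_0=3,\qquad g(t)=1\ \text{ if }d_0\ge4.$$

THEOREM 2.2. *Assume* (E) *and* (M₂). *Let $\mathcal I_t$ be the number of sites of height at most $t$ visited by both $X$ and $\widetilde X$. Then $E_{0,0}[\mathcal I_t;D=\widetilde D=\infty]\le Cg(t)$ for $t\ge1$.*

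In the setting of [8] we obtain the following.

COROLLARY 2.3. *Assume* (E), *and that for some $\delta>0$ and $M<\infty$, $\mathbb P$-almost surely,*
$$\sum_{z:\,h(z)\ge0}\pi_{0z}=1,\qquad\sum_zh(z)\pi_{0z}\ge\delta,\qquad\sum_z|z|^2\pi_{0z}\le M^2.$$
*Then* (i)–(iv) *hold with $v=E_0X_\tau/E_0\tau$, and*
$$\mathbb E|E_0^\omega X_n-E_0X_n|^2\le Cg(n).\tag{2.1}$$
*Moreover $n^{-1/2}\max_{k\le n}|E_0^\omega X_k-kv|\to0$ almost surely, so the walk may also be centered at its quenched mean.*

In [8], the bound $\sqrt n$ in (2.1) required more than three moments and a rational $\hat u$. The three orders in $g$ are those predicted in [9].

Sections 3–5 prove (iv)⇒(iii), Theorem 2.2 and Corollary 2.3. The implications (iii)⇒(ii)⇒(i) are immediate. Section 6 proves (i)⇒(iv). Constants $c,C\in(0,\infty)$ may change from line to line.

**3. Preliminaries for the proof.** We recall the regeneration structure of [12] in a form that needs neither ellipticity nor bounded steps. If $h(X_n)\to\infty$ almost surely, the path has a lowest point, and hence $\beta>0$. In this section assume $\beta>0$ and $\sup_nh(X_n)=\infty$ almost surely.

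An *attempt* begun at a record time $\rho$ *fails* when the walk first goes below height $h(X_\rho)$. If $\rho$ is also a stopping time, no site at or above that height has been used before $\rho$. So under $P_0$ the attempt is independent of the past and is a translated copy of the walk stopped at $D$.

Given a time $s$, begin an attempt at the first record time $\ge s$, and after each failure begin another at the next record time. The number $N_s$ of attempts is geometric with parameter $\beta$ and independent of $(X_j)_{j\le s}$. The successful attempt begins at the first regeneration time $\ge s$. In particular there are infinitely many regeneration times, and $h(X_n)\to\infty$.

For a finite path $\gamma=(x_0,\dots,x_m)$ put
$$|\gamma|=m,\quad[\gamma]=\{x_0,\dots,x_{m-1}\},\quad H(\gamma)=h(x_m-x_0),\quad R(\gamma)=m+\max_j|x_j-x_0|,$$
$$\pi(\gamma)=\prod_{j<m}\pi_{x_jx_{j+1}},\qquad p(\gamma)=\mathbb E\pi(\gamma).$$
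The weight $\pi(\gamma)$ depends only on the environment in $[\gamma]$. Paths start at $0$ unless translated, $\gamma\eta$ denotes concatenation, and $X_{i,j}=(X_i,\dots,X_j)$.

Call $\gamma$ a *bridge* if $h(x_0)\le h(x_j)<h(x_m)$ for $j<m$. A *slab* is a nontrivial bridge that is not a concatenation of two nontrivial bridges. The $\hat P$-probability that the walk follows a bridge $\gamma$ and then regenerates is $p(\gamma)$, and $p$ is multiplicative on bridges. So under $\hat P$ the walk is a concatenation of i.i.d. slabs with law $p$. The same holds under $P_0$ after the first regeneration time. Since $h(Y_1)>0$, there is $c_1>0$ with
$$\hat P(h(Y_k)<c_1k)\le e^{-c_1k}.\tag{3.1}$$

Fix $w\in\mathcal J$ with $h(w)>0$. Except in Section 6, we assume (E) and (M₂) from now on, and scale $\hat u$ so that $h(w)=1$.

LEMMA 3.1. *Let $H_0=\sup_{j<D}h(X_j)$. Then $E_0[D+H_0;D<\infty]<\infty$.*

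PROOF. Begin an attempt at each of the first $m$ record times. A failed attempt lies before the first regeneration time or within one of the first $m$ slabs. Counting those whose duration plus rise exceeds $r$ gives
$$mP_0(D<\infty,\,D+H_0>r)\le o(m)+m\hat E[\tau;\tau+h(X_\tau)>r].$$
Divide by $m$, let $m\to\infty$, and integrate over $r$. □

Define two functions of the environment:
$$a(x)=\sum_{\text{bridges }\gamma\text{ from }0\text{ to }x}\pi(\gamma),\qquad b(S)=P_0^\omega(X_j\in S\text{ for some }j<D).$$
Write $b(x)=b(\{x\})$. No bridge to $x$ extends another, so $a(x)\le b(x)\le1$. By (3.1),
$$\sum_{h(x)\le t}\mathbb Ea(x)=\sum_{k\ge0}\hat P(h(Y_k)\le t)\le Ct,\qquad t\ge1.\tag{3.2}$$
The variable $a(y)$ depends only on sites lower than $y$, and $b(S)$ only on sites outside $S$. Hence for every bridge $\sigma$,
$$\mathbb E[a(y)\pi(y+\sigma)b(y+[\sigma])]=p(\sigma)\,\mathbb E[a(y)b(y+[\sigma])].\tag{3.3}$$

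The following estimate is proved in Section 5.

PROPOSITION 3.2. *For $t\ge1$,*
$$K(t):=\sup_z\sum_{x:\ h(x)\le t,\ h(x+z)\le t}\mathbb E[a(x)b(x+z)]\le Cg(t).$$

**4. Bound for the variance of quenched expectations.** We first assemble slabs into blocks whose size is controlled by their height. Two standard facts are used [5, Theorems 1.5.2 and 3.3.1]. A random walk with square integrable steps, stopped at a square integrable stopping time, is square integrable. If its drift is positive, its first passage time above $0$ is square integrable.

Under $\hat P$, cut the sequence of slabs after each occurrence of the one-step slab $(0,w)$. The resulting paths $\eta_i$ are i.i.d., with $H(\eta_i)\ge1$ and $R(\eta_i)\in L^2$. Fix $c_0>\hat ER(\eta_1)/\hat EH(\eta_1)$. The first *block* is $\eta_1\cdots\eta_m$, where $m$ is the first index with $\sum_{i\le m}(c_0H(\eta_i)-R(\eta_i))>0$. Repeating this rule splits the walk into i.i.d. blocks $\sigma_1,\sigma_2,\dots$, of heights $H_1,H_2,\dots$. Their law is $p$ restricted to the set $\mathcal B$ of possible blocks, and
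$$H_k\ge1,\qquad R(\sigma_k)\le c_0H_k,\qquad\hat EH_1^2<\infty.$$

Let $\mathcal B^*$ be the set of finite concatenations of blocks, including the trivial path. Since each block ends with the slab $(0,w)$, we have a *spacing property*: along any path, the times $j$ with $X_{0,j}\in\mathcal B^*$ occur at heights at least $1$ apart.

Fix $t\ge1$ and put
$$\phi(r)=1\wedge(r/\sqrt t),\qquad\varepsilon(t)=\sqrt t\,\hat E[H_1\phi(H_1)^2]=\hat E\min(H_1^3t^{-1/2},H_1t^{1/2}).$$
Then $\varepsilon(t)\ge t^{-1/2}$. Summing two geometric series shows that, for $\kappa\ge1$,
$$\sum_{j\ge0}\varepsilon(\kappa2^j)\le C\hat EH_1^2<\infty.\tag{4.1}$$

PROPOSITION 4.1. *Let $f:\mathcal B^*\to[-1,1]$ vanish on the trivial path. Suppose that $\psi(\gamma,\sigma)=f(\gamma\sigma)-f(\gamma)$ satisfies*
$$\sum_{\sigma\in\mathcal B}p(\sigma)\psi(\gamma,\sigma)=0,\qquad|\psi(\gamma,\sigma)|\le t^{-1/2}H(\sigma)\mathbb 1\{H(\gamma)<t\}.$$
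*On $\{D=\infty\}$ let $f(X)$ be the eventual value of $f(\sigma_1\cdots\sigma_k)$. Then*
$$V:=\mathbb E\big[E_0^\omega[f(X);D=\infty]^2\big]\le C\varepsilon(t).$$

PROOF. *Step 1. Expansion.* Let $\gamma\in\mathcal B^*$ end at $x$, with $s=h(x)<t$. Define two measures on pairs of paths $(X',\widetilde X)$:
$$\begin{aligned}\mu_\gamma&=\mathbb E\big[\pi(\gamma)\,P_x^\omega(\,\cdot\,;D=\infty)\otimes P_0^\omega\big],\\ \mu'_\gamma&=P_x(\,\cdot\,;D=\infty)\otimes\mathbb E[\pi(\gamma)P_0^\omega].\end{aligned}$$
Thus $X'$ is the continuation of $\gamma$. Under $\mu'_\gamma$ it has an environment of its own. Let $\sigma'$ be its first block.

On $\{\widetilde D=\infty\}$, let $\Phi^>$ be the value of $f$ at the first block boundary of $\widetilde X$ of height $>s$. Define $\Phi^\ge$ likewise with height $\ge s$. Set both to $0$ on $\{\widetilde D<\infty\}$. Write $f(X)f(\widetilde X)$ as a double sum of increments, and group the terms by the block that starts higher. By symmetry of the two walks,
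$$V=\sum_{\gamma\in\mathcal B^*:\,H(\gamma)<t}\int\psi(\gamma,\sigma')(\Phi^>+\Phi^\ge)\,d\mu_\gamma.$$
Each integral vanishes if $\mu_\gamma$ is replaced by $\mu'_\gamma$. Let $\Phi$ be either $\Phi^>$ or $\Phi^\ge$.

*Step 2. Cancellation.* Let $T$ be the first time that $\widetilde X$ is in the range of $X'$. Then $(X',\widetilde X_{\cdot\wedge T})$ has the same distribution under $\mu_\gamma$ and $\mu'_\gamma$. Indeed, for a finite path $\eta$, the quenched probability of any event on which $X'$ stays at heights $\ge s$ and avoids $[\eta]$ is independent of $\pi(\gamma)\pi(\eta)$.

We approximate $\Phi$ by a function $\Phi^*$ of the stopped path $\widetilde X_{\cdot\wedge T}$. Put $\Phi^*=0$ if the stopped path reaches a negative height. Otherwise call a finite $j\le T$ a *cut* if $\widetilde X_{0,j}\in\mathcal B^*$ and the stopped path stays at heights $\ge h(\widetilde X_j)$ after time $j$. Let $\Phi^*=f(\widetilde X_{0,j})$, where $j$ is the first cut of height $>s$ (respectively $\ge s$), or the last cut if there is no such cut.

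Suppose $\widetilde D=\infty$, and let $\tilde\sigma=\widetilde X_{m,m'}$ be the block with $h(\widetilde X_m)\le s<h(\widetilde X_{m'})$. Then $T\ge m$. Up to any block boundary not exceeding $T$, the cuts are exactly the block boundaries. So $\Phi^*=\Phi$ if $T\ge m'$. If $T<m'$, both are values of $f$ at extensions of $\widetilde X_{0,m}$ by blocks of total height at most $H(\tilde\sigma)$. They then differ by at most $4\phi(H(\tilde\sigma))$.

If $\widetilde D<\infty$, then $\Phi=0$, and $\Phi^*\ne0$ forces $T<\widetilde D$ and hence $\widetilde H_0\ge s$. Altogether,
$$|\Phi-\Phi^*|\le4\phi(H(\tilde\sigma))\mathbb 1\{\widetilde D=\infty,\ X'\text{ visits }[\tilde\sigma]\}+\mathbb 1\{\widetilde D<\infty,\ \widetilde H_0\ge s\}.$$
The two integrals of $\psi\Phi^*$ agree, and $|\psi|\le2\phi(H(\sigma'))$. Therefore $V\le C(I+I'+J+J')$, where
$$\begin{aligned}I&=\sum_\gamma\int\phi(H(\sigma'))\phi(H(\tilde\sigma))\mathbb 1\{\widetilde D=\infty,\ X'\text{ visits }[\tilde\sigma]\}\,d\mu_\gamma,\\ J&=\sum_\gamma\int\phi(H(\sigma'))\mathbb 1\{\widetilde D<\infty,\ \widetilde H_0\ge H(\gamma)\}\,d\mu_\gamma,\end{aligned}$$
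and $I',J'$ are defined in the same way with $\mu'_\gamma$.

*Step 3. The terms $J$ and $J'$.* At most $\widetilde H_0+1$ blocks of $X$ start at heights $\le\widetilde H_0$. Treating the last one separately, their total height is at most
$$2\widetilde H_0+1+\sum_{k\ge1}H_k\mathbb 1\{H_k>k\}.$$
Lemma 3.1 and $\hat EH_1^2<\infty$ give $J\le Ct^{-1/2}$. By the spacing property,
$$J'\le\hat E\phi(H_1)\,E_0[H_0+1;D<\infty]\le Ct^{-1/2}.$$

*Step 4. The term $I$.* Put
$$W=t^{-1/2}\sum_{\sigma\in\mathcal B}H(\sigma)\phi(H(\sigma))\sum_{h(y)\le t}\mathbb E[a(y)\pi(y+\sigma)b(y+[\sigma])].$$
By (3.3), the inner sum is at most $p(\sigma)|\sigma|K(2t)$ if $H(\sigma)\le\sqrt t$. By (3.2), it is always at most $Ctp(\sigma)$. So Proposition 3.2 bounds it by $Ctp(\sigma)\phi(H(\sigma))$, and $W\le C\varepsilon(t)$.

Now $I$ is the $P_{0,0}$-expectation, on $\{D=\widetilde D=\infty\}$, of a sum over blocks of $X$. Fix a block $\tilde\sigma$ of $\widetilde X$, of height $\widetilde H$, and consider the blocks of $X$ that start in its height range. All but the last have total height at most $\widetilde H$. They contribute at most
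$$t^{-1/2}\widetilde H\phi(\widetilde H)\mathbb 1\{X\text{ visits }[\tilde\sigma]\}.$$
The last one, say the $k$th block, contributes only if it meets $[\tilde\sigma]$ itself, because later blocks are too high. Its contribution is then at most $\frac12(\phi(H_k)^2+\phi(\widetilde H)^2)$. Each $k$ arises from only one $\tilde\sigma$. By symmetry, $I\le2W$.

*Step 5. The term $I'$.* Let $\Psi(S)=\hat E[\phi(H_1);X\text{ visits }S]$, so that $\Psi\le Ct^{-1/2}$. Then
$$I'\le\sum_{\sigma\in\mathcal B}\phi(H(\sigma))\sum_{y,\gamma}\mathbb E[a(y)\pi(y+\sigma)\pi(\gamma)]\,\Psi(y-x+[\sigma]).$$
Here $\gamma\in\mathcal B^*$ ends at $x$, with $h(y)\le h(x)<t\wedge(h(y)+H(\sigma))$. Fix $\sigma$ and write $H=H(\sigma)$.

By spacing, the paths $\gamma$ for which $[\gamma]$ meets $y+[\sigma]$ have total weight at most $(H+1)b(y+[\sigma])$. Their contribution to $I'$ is at most $CW$.

For the other $\gamma$ the expectation equals $p(\sigma)\mathbb E[a(y)\pi(\gamma)]$. Spacing and (3.2) bound their part of the inner sum by $Cp(\sigma)H\sqrt t$. Since $a\le b$, it is also at most
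$$p(\sigma)K(t)\sum_{h(z)\le0}\Psi(z+[\sigma])\le p(\sigma)K(t)|\sigma|\,\hat E\big[\phi(H_1)\,\#\{j:h(X_j)\le H\}\big].$$
The cardinality is at most $c_0\sum_{1\le k\le H+1}H_k$, so this is at most $Cp(\sigma)H^2$. The smaller of the two bounds is $Cp(\sigma)\sqrt t\,H\phi(H)$. Hence $I'\le C\varepsilon(t)$. □

PROOF OF (iv)⇒(iii). Let $\bar B_n=\bar B_n(X)$ be the polygonal version of $B_n$. Under $\hat P$, $X_j/j\to v$ almost surely, and $\bar B_n$ converges weakly to Brownian motion with matrix $\mathfrak D$. This is the usual consequence of Donsker's theorem for $Y_k-\tau_kv$, of $\tau_k/k\to\hat E\tau$, and of the fact that the largest of the first $k$ slabs has size $o(\sqrt k)$; see [11].

Let $F$ be one of the countably many test functions of Lemma A.3. Inserting a path $\sigma$ into the walk moves the graph of $\bar B_n$ by at most $CR(\sigma)/\sqrt n$ in Hausdorff distance. So
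$$f_0(\gamma)=\hat EF(\bar B_n(\gamma X))-\hat EF(\bar B_n(X)),\qquad\gamma\in\mathcal B^*,$$
is bounded, and its increments are centered and bounded by $CH(\sigma)/\sqrt n$.

Suppose $F$ depends only on the time interval $[0,S]$. Fix $\kappa>1+Sh(v)$, and freeze $f_0$ at the first block boundary of height at least $t=\kappa n$. A fixed multiple of the resulting function $f_n$ satisfies the hypotheses of Proposition 4.1. By (4.1), $E_0^\omega[f_n(X);D=\infty]\to0$ almost surely along $n=2^j$.

By the law of large numbers, $f_n(X)=F(\bar B_n)-\hat EF(\bar B_n)$ for all large $n$, $\hat P$-almost surely. Bounded convergence and Lemma A.3 now show that $\bar B_{2^j}$ converges to Brownian motion under $P_0^\omega(\,\cdot\mid D=\infty)$, for almost every $\omega$ for which this law is defined. For $\theta=n/2^j\in[1,2)$ we have $\bar B_n(\cdot)=\theta^{-1/2}\bar B_{2^j}(\theta\,\cdot)$. So Brownian scaling gives convergence along the full sequence.

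By translation invariance the same holds from all starting points simultaneously. Under $P_0^\omega$, given the path up to the first regeneration point $x$, the remainder has law $P_x^\omega(\,\cdot\mid D=\infty)$. A finite initial segment does not affect the limit, and (iii) follows. □

**5. Bound for the intersections of two paths.** We treat first walks in independent environments, then common regeneration points in a shared environment, and finally arbitrary common points. In this section all sites lie in the group $\mathbb G$ generated by $\mathcal J$.

Let $L=\{-jw:j\ge1\}$. For $k,l\ge1$, let $e_{k,l}(z)$ be the $\hat P\otimes\hat P$-probability that
$$L\cup[X_{0,\tau_k}]\quad\text{and}\quad z+\big(L\cup[\widetilde X_{0,\tilde\tau_l}]\big)\quad\text{are disjoint}.\tag{5.1}$$
Put $e_{k,l}=1$ if $kl=0$. The rays will allow us to attach a common starting point to the two paths.

LEMMA 5.1. *There is a finite set $F\subset\mathbb G\setminus\mathbb Zw$ such that, for $1/2\le s<1$,*
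$$(1-s^2)\sum_{k\ge1}s^{2k}\max_{z\in F}e_{k,k}(z)\ge\frac c{g(1/(1-s))}-2(1-s).$$

PROOF. Work under $P=\hat P\otimes\hat P$, with additional independent variables $N,\widetilde N$ such that $P(N\ge k)=P(\widetilde N\ge k)=s^k$ for $k\ge0$. Put
$$e(z)=Ee_{N,\widetilde N}(z),\qquad\Gamma(z)=\sum_{k,l\ge0}s^{k+l}P(Y_k=z+\widetilde Y_l).$$
The pairs $(k,l)$ with $Y_k=z+\widetilde Y_l$ are ordered by height. Restarting at the first one gives
$$P(Y_k=z+\widetilde Y_l\text{ for some }k\le N,\ l\le\widetilde N)=\Gamma(z)/\Gamma(0).\tag{5.2}$$
Conditioning on $N,\widetilde N\ge1$, we get $e(z)\le1-s^2+1-\Gamma(z)/\Gamma(0)$. By Lemma A.2,
$$\Gamma(0)e(z)\le C(1+|z|).\tag{5.3}$$

Let $S_k$ consist of $[X_{\tau_k,\tau_{k+1}}]$ and the points of $Y_{k+1}+L$ of height at least $h(Y_k)$. Define $\widetilde S_l$ similarly, and put
$$\nu(z)=P\big((S_0-Y_1)\cap(z+\widetilde S_0-\widetilde Y_1)\ne\varnothing\big).$$
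The cardinality and the radius of $S_0-Y_1$ are at most $CR(X_{0,\tau})$. So (M₂) gives $\sum_z(1+|z|)\nu(z)<\infty$.

Fix $y$, and suppose $S_k$ meets $y+\widetilde S_l$ for some $k\le N$, $l\le\widetilde N$. Take such a pair with $k+l$ maximal. We claim that, if $k<N$ and $l<\widetilde N$, the next $N-k$ and $\widetilde N-l$ slabs satisfy (5.1) with $z=y+\widetilde Y_{l+1}-Y_{k+1}$.

The two continuations are disjoint by maximality. Since $h(y+\widetilde Y_l)<h(Y_{k+1})$, every point of $y+\widetilde Y_{l+1}+L$ high enough to lie on the continuation of $X$ belongs to $y+\widetilde S_l$. By maximality it is avoided. The same holds with the walks exchanged. Finally, if the two rays met, one continuation would start on the other's ray or at the other's starting point, which has just been excluded. This proves the claim.

Now sum over $y$. Using $Y_k\in S_k$, (5.2) and $\sum_y\Gamma(y)=(1-s)^{-2}$, we obtain
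$$\frac{(1-s)^{-2}}{\Gamma(0)}\le\sum_{k,l\ge0}s^{k+l}\sum_z\nu(z)e(z).$$
That is, $\sum_z\nu(z)\Gamma(0)e(z)\ge1$. By (5.3), the terms outside some finite set $F$, independent of $s$, add up to at most $1/2$. So $e(z)\ge c/\Gamma(0)$ for some $z\in F$.

Monotonicity gives $e(z)\le(1-s^2)\sum_{k\ge0}s^{2k}e_{k,k}(z)$. Remove the term $k=0$ and apply Lemma A.2. Points of $\mathbb Zw$ can be discarded from $F$, since $e_{k,k}$ vanishes there for $k\ge1$. □

LEMMA 5.2. *For $t\ge1$, $A(t):=\sum_{h(x)\le t}\mathbb E[a(x)^2]\le Cg(t)$.*

PROOF. For each $z\in F$ take the bridges $\gamma,\tilde\gamma$ of Lemma A.1, ending at $x$ and $x+z$. Let $m_0$ bound all their lengths. Let $q(t)$ be the $P_{0,0}$-probability that $D=\widetilde D=\infty$ and the walks have at most $m_0$ common regeneration points of height less than $t$.

Stop two independent $\hat P$-walks when they first reach height $c_1k$ or more, and call the stopped paths $\eta,\tilde\eta$. By (3.1), (5.1) and Lemma A.1, the three sets
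$$[\gamma]\cup[\tilde\gamma],\qquad x+[\eta],\qquad x+z+[\tilde\eta]$$
are disjoint with probability at least $e_{k,k}(z)-2e^{-c_1k}$. Each such pair $(\eta,\tilde\eta)$ has probability at most $\beta^{-2}p(\eta)p(\tilde\eta)$.

Under $P_{0,0}$, the walks begin with $\gamma\eta$ and $\tilde\gamma\tilde\eta$ with probability $\mathbb E[\pi(\gamma)\pi(\tilde\gamma)]p(\eta)p(\tilde\eta)$. These events are disjoint for different pairs. On each of them, every common regeneration point below height $c_1k$ lies in $[\gamma]$. Therefore
$$q(c_1k)\ge c\max_{z\in F}e_{k,k}(z)-Ce^{-c_1k}-2P_0(D<\infty,\ H_0\ge c_1k).$$
The subtracted terms are summable in $k$ by Lemma 3.1. Since $q$ is nonincreasing, Lemma 5.1 with $s^2=e^{-c_1\lambda}$ gives, for small $\lambda$,
$$\int_0^\infty\lambda e^{-\lambda t}q(t)\,dt\ge\frac c{g(1/\lambda)}-C\lambda\ge\frac c{2g(1/\lambda)}.$$

On the other hand,
$$\sum_{h(x)<t}\mathbb E[a(x)^2]\,q(t-h(x))\le m_0.$$
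Indeed, the summand is the probability that $D=\widetilde D=\infty$ and $x$ is among the last $m_0$ common regeneration points below height $t$. Integrating against $\lambda e^{-\lambda t}dt$ yields $\sum_xe^{-\lambda h(x)}\mathbb E[a(x)^2]\le Cg(1/\lambda)$. The choice $\lambda=1/t$ proves the lemma for large $t$, and monotonicity of $A$ covers the rest. □

PROOF OF PROPOSITION 3.2. By (3.2), $K(t)<\infty$. Let $b'(x)$ be the quenched probability that $x$ is visited before $D$ and $D<\infty$. Lemma 3.1 gives $\sum_x\mathbb Eb'(x)<\infty$. On $\{D=\infty\}$ every visited site lies in a slab, so
$$b(x+z)\le b'(x+z)+\sum_{\text{slabs }\sigma}\ \sum_{u\in[\sigma]}a(y)\pi(y+\sigma),\qquad y=x+z-u.$$
Fix $z,\sigma,u$ and consider
$$\Sigma=\sum_{x:\ h(x)\le t,\ h(y)\le t}\mathbb E[a(x)a(y)\pi(y+\sigma)].$$
The Cauchy–Schwarz inequality gives $\Sigma\le A(t)$. We also claim that
$$\Sigma\le p(\sigma)\big(A(t)+|\sigma|K(t)\big).\tag{5.4}$$

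To see this, split the bridges $\gamma$ in $a(x)$ according to whether $[\gamma]$ meets $y+[\sigma]$. For those that do not, $\pi(y+\sigma)$ is independent of the other factors. They contribute at most $p(\sigma)A(t)$.

The total weight of the others is at most the quenched probability that the first entrance into $y+[\sigma]$ occurs before $D$ and at height at most $t$. This probability does not depend on the environment in $y+[\sigma]$, so $p(\sigma)$ again factors out. Then bound the probability by the sum of $b(y+u')$ over $u'\in[\sigma]$ with $h(y+u')\le t$. Summing over $y$ gives (5.4).

Since $\hat E\tau^2<\infty$, there is a finite set of slabs outside which $\sum p(\sigma)|\sigma|^2\le1/2$. Use $\Sigma\le A(t)$ on this set and (5.4) elsewhere. The result is
$$K(t)\le C+CA(t)+\tfrac12K(t),$$
and Lemma 5.2 finishes the proof. □

PROOF OF THEOREM 2.2. Each site counted by $\mathcal I_t$ lies in a slab of $\widetilde X$ that starts at height at most $t$ and is visited by $X$. By (3.2) and (3.3), the expectation is at most
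$$K(2t)\hat E\tau^2+Ct\,\hat E[\tau;h(X_\tau)>t]\le Cg(t).\qquad□$$

PROOF OF COROLLARY 2.3. Here $D=\infty$, and $h(X_n)\to\infty$ by the martingale law of large numbers. By Cauchy–Schwarz, each step strictly increases the height with quenched probability at least $\delta^2/(M|\hat u|)^2$. So $\tau$ has a geometric tail. Also $\sum_{j<\tau}|X_{j+1}-X_j|$ is at most $M\tau$ plus a stopped martingale with second moment at most $M^2E_0\tau$. Thus (M₂) holds.

Proposition 4.3 of [8] bounds the left side of (2.1) by a constant times the expected number of common points of the two walks before time $n$. It allows a real direction and any moment above one. For $C'$ large, Chebyshev's inequality gives $P_0(h(X_n)>C'n)\le C/n$. So points above height $C'n$ contribute $O(1)$, and Theorem 2.2 gives (2.1).

Finally, Proposition 4.1 and Theorems RS1 and RS2(a,b) of [8] show that a bound $O(n^{2\alpha})$ in (2.1), with $\alpha<1/2$, implies the last assertion. These results are stated there for real directions and require only two moments. □

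**6. From annealed tightness to second moments.** In this section we assume only (i), and prove (iv). Rescale $\hat u$ and the norm so that $h(v)=1$ and $|h(x)|\le|x|$. Put
$$Z_j=X_j-jv,\qquad\zeta_j=h(Z_j)=h(X_j)-j.$$
By (i), $\sup_jh(X_j)=\infty$ almost surely.

LEMMA 6.1. *$\beta>0$.*

PROOF. Let $\beta(t)$ be the $P_0$-probability of reaching height $t$ or more before $D$. It decreases to $\beta$. Starting from time $0$, mark successively the first time at which the height has risen by at least $2t$ since the previous mark. The marks are record times. The attempt begun at a mark fails after a rise in $[t,2t)$ with probability $\beta(t)-\beta(2t)$, independently for different marks.

By (i), with probability at least $1/2$ we have $|\zeta_j|\le t/3$ for $j\le ct^2$. During that time the height never drops by $t$, and marks are at most $4t$ steps apart. So $(1-\beta(t)+\beta(2t))^{c't}\ge1/2$ for large $t$. Summing over dyadic multiples of $t$ gives
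$$\beta(t)\le\beta+C/t.\tag{6.1}$$

Let $k=2d+1$, and apply (i) at times $m^2,m^3,\dots,m^k$. For large $m$, with probability at least $1/2$,
$$|X_j|\le Cm^2\ \text{ for }j\le m^2,\qquad h(X_j)\ge j/2\ \text{ for }m^2\le j\le m^k.$$
Then a lowest point $x$ of $X_{0,m^k}$ has $|x|\le Cm^2$. From its first visit to $x$, the walk rises by $m^k/2$ before going below $h(x)$. The quenched Markov property and a union bound give $1/2\le Cm^{2d}\beta(m^k/2)$. If $\beta=0$, this contradicts (6.1). □

The regeneration structure of Section 3 is now available, and (i) also holds under $\hat P$. We shall twice use the following observation about a slab $X_{0,\tau}$. If $r\ge1$ and $1\le s\le\tau$, then
$$\zeta_j\le r\text{ on }[0,\tau]\ \text{ and }\ \zeta_j\ge-r\text{ on }[s,\tau]\quad\Longrightarrow\quad\tau\le s+5rN_s.\tag{6.2}$$
Indeed, during $[s,\tau]$ an attempt can fail only within $2r$ steps, and the wait for a record is at most $2r+1$.

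LEMMA 6.2. *We have $\hat E\tau^{3/2}<\infty$, $\hat E|Z_\tau|^2<\infty$ and $\hat EZ_\tau=0$. Also $X_j/j\to v$ $\hat P$-almost surely.*

PROOF. Put $m(n)=\hat E[\tau\wedge n]$ and $Z^*=\max_{j\le\tau}|Z_j|$. On the event $\max_{j\le n}|Z_j|\le C\sqrt n$ there are at least $c\sqrt n$ record times in $[0,n]$. Hence
$$\sum_{k\ge0}\hat P(\tau_k\le n)=\sum_{j\le n}P_0(j\text{ is a record time},\ j<D)\ge c\sqrt n.$$
By Wald's identity the left side is at most $2n/m(n)$. So $m(n)\le C\sqrt n$.

For $k=[n/(4m(n))]$, Markov's inequality gives $\hat P(\tau_k\ge n)\le1/4$. So by (i), with probability at least $1/2$ each of the first $k$ slabs has $Z^*\le C\sqrt n$. By independence,
$$\hat P(Z^*>C\sqrt n)\le Cm(n)/n.$$
From (6.2) with $s=1$,
$$\hat P(\tau>n)\le\hat P(Z^*>n^{0.9})+Ce^{-cn^{0.1}}.$$
Starting from $m(n)\le C\sqrt n$, these two bounds give $\hat P(\tau>n)\le Cn^{-0.9}$, so $m(n)\le Cn^{0.1}$. A second round gives $\hat P(Z^*>r)\le Cr^{-1.8}$ and $\hat P(\tau>n)\le Cn^{-1.62}$. Thus $\hat EZ^*$ and $\hat E\tau^{3/2}$ are finite.

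It follows from (i) that $Z_{\tau_k}/\sqrt k$ is tight. By the classical converse to the central limit theorem, $Z_\tau$ has mean zero and finite variance. The last assertion follows from the strong law and $\hat EZ^*<\infty$. □

From now on $n$ runs over the powers of $2$. Call events $\mathcal E_n$ *rare* if $\sum_nn\hat P(\mathcal E_n)<\infty$. We use the Hsu–Robbins theorem [4] in its maximal form, which follows from Ottaviani's inequality: for a centered random walk $S_k$ with finite variance, the events $\{\max_{k\le Cn}|S_k|>\delta n\}$ are rare for all $C,\delta>0$.

Let $\mathcal P_n$ be sets of slabs, and let $\mathcal E_n$ be the event that some slab beginning by time $n$ belongs to $\mathcal P_n$. Then
$$(\mathcal E_n)\text{ rare}\quad\Longrightarrow\quad\sum_nn^2\hat P(X_{0,\tau}\in\mathcal P_n)<\infty.\tag{6.3}$$
To see this, decompose according to the first such slab:
$$\hat P(\mathcal E_n)\ge\hat P(X_{0,\tau}\in\mathcal P_n)\sum_{k\le cn}\big(\hat P(\tau_k\le n)-\hat P(\mathcal E_n)\big).$$
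For small $c$ and large $n$, the sum is at least $cn/2$.

Fix a dyadic number $\delta=2^{-i}\le1$, and take $n$ large enough that $\ell=\delta n$ is an integer. Call a slab $X_{0,\tau}$ *regular* if

(a) $|\zeta_j|\le\ell$ at every record time $j\le\tau$, and

(b) any two of its visits to the same site are at most $\ell$ steps apart.

LEMMA 6.3. *For every such $\delta$, $\sum_nn^2\hat P(\tau\le8n,\ X_{0,\tau}\text{ is not regular})<\infty$.*

PROOF. Let $T$ be the first time the height is at least $10n$. Let $\mathcal E_n$ be the event that $|\zeta_j|>\ell/2$ at some record time $j\le T$. Under $P_0$, the first such time is a regeneration time with conditional probability $\beta$. So
$$\beta\hat P(\mathcal E_n)\le\hat P\Big(\max_{k\le Cn}|\zeta_{\tau_k}|>\ell/2\Big)+\hat P(h(Y_{Cn})<10n).$$
Taking $C$ to be a large integer and using (3.1), we see that the $\mathcal E_n$ are rare.

Let $\mathcal L_n$ be the event that $X_i=X_j$ for some $i<j\le T$ with $j-i>\ell$. Given $\omega$, the walk conditioned on $D=\infty$ is a time-homogeneous Markov chain. For such $i,j$, the conditional laws of $\zeta_T$ at times $i$ and $j$ are therefore translates of each other by $j-i$. They cannot both give mass more than $1/2$ to $[-\ell/2,\ell/2]$. So on $\mathcal L_n$ the martingale $\hat P(|\zeta_T|>\ell/2\mid\omega,X_{0,j})$ reaches $1/2$. Doob's inequality gives $\hat P(\mathcal L_n)\le2\hat P(\mathcal E_n)$.

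Off $\mathcal E_n\cup\mathcal L_n$ we have $T\ge9n$, and every slab of length at most $8n$ that begins by time $n$ is regular. Apply (6.3). □

LEMMA 6.4. *For every $\epsilon>0$ there is $\delta$ such that, for all large $n$,*
$$\hat P(4n<\tau\le8n,\ X_{0,\tau}\text{ is regular})\le\epsilon n^{-1}\hat E[\tau;\tau>n].$$

PROOF. *Step 1. Alarms.* Work under $P_0$. A record time $\rho\le j$ is *alive* at time $j$ if the attempt begun at $\rho$ has not failed by time $j$. Call $s$ an *alarm* if no record time in $[s-n,s]$ is alive at $s$. Call an alarm $s$ *primary* if some record time $\rho$ is alive at $s$ and $[\rho,s)$ contains no alarm. These properties are determined by $X_{0,s}$.

The primary alarms in a slab are more than $n$ steps from its beginning and from each other. So a slab of length $m$ contains at most $(m/n)\mathbb 1\{m>n\}$ of them. If $m>n+1$, the time just before its end is an alarm, and its earliest alarm is primary.

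*Step 2. A likely event.* As in [8], generate the walk from stacks of steps $(\Delta_{x,i})_{i\ge1}$, i.i.d. with law $\omega_x$ given $\omega$. The $i$th departure from $x$ uses $\Delta_{x,i}$. Put $U_x=\sup_i(h(\Delta_{x,i})-i)^+$. Every upward step is itself a slab, so $E_0[(h(X_1)^+)^2]<\infty$ by Lemma 6.2. Hence
$$\bar U:=E_0U_0\le\sum_iE_0(h(X_1)-i)^+<\infty.$$

Given a time $s$, call a site *new* if it is not in $[X_{0,s}]$. List the new sites $z_1,z_2,\dots$ in order of first visit. Their stacks are i.i.d. and independent of $X_{0,s}$. Fix $k_0$ with $(1-\beta)^{k_0}\le\epsilon/2$. Let $\mathcal O_s$ be the event that $N_{s+\ell}\le k_0$ and
$$\sum_{i\in I}U_{z_i}\le(\bar U+1)|I|\quad\text{for every integer interval }I\subset[1,20n]\text{ with }|I|\ge\ell.$$
For fixed $\delta$ and large $n$, the strong law gives $P_0(\mathcal O_s^c\mid X_{0,s})\le\epsilon$ for all $s$.

*Step 3. A deterministic claim.* We show that, for small $\delta$, a regular slab of length at most $8n$ has length at most $4n$ if $\mathcal O_s$ holds at its earliest alarm $s$. Shift space and time so that the slab is $X_{0,\tau}$. The constants $A_i$ below depend only on $\bar U$.

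By (a), $\zeta_j\le\ell$ throughout the slab. Since no $j<s$ is an alarm, (a) also gives
$$\zeta_j\ge-n-\ell\quad\text{for }0\le j<s.\tag{6.4}$$

Next, if $s\le i\le j\le\tau$ and $X_i,\dots,X_{j-1}$ are new, then
$$h(X_j)-h(X_i)\le A_1(j-i+\ell).\tag{6.5}$$
Indeed, by (b) all visits to these sites before time $j$ occur in $[i-\ell,j)$. So their numbers $k_x$ of such visits add up to at most $j-i+\ell$, and their indices in the list lie in an interval of that length. Erase the loops of $X_{i,j}$. What remains uses at most one step from each site $x$, and that step gains at most $k_x+U_x$ in height. This proves (6.5) with $A_1=\bar U+2$.

By (b), $X_j$ is new for $s+\ell\le j<\tau$. For such $j$, let $\rho\le j<\rho'$ be consecutive record times. Applying (6.5) to the step that ends at time $\rho'$ gives $h(X_{\rho'})-h(X_\rho)\le2A_1\ell$. By (a), $\rho'-\rho\le(2A_1+2)\ell$. Applying (6.5) to $[j,\rho']$ now gives
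$$\zeta_j\ge-A_2\ell\quad\text{for }s+\ell\le j\le\tau,\tag{6.6}$$
where we may take $A_2\ge1$.

For $s\le j\le(s+\ell)\wedge\tau$, follow the walk from time $j$ until it is at a site that is not new, or until time $(s+\ell)\wedge\tau$. In the first case its height is then at least $s-n-2\ell$, by (b) and (6.4). In the second it is at least $s-A_2\ell$. By (6.5) it has gained at most $2A_1\ell$ on the way. Together with (6.6), this gives
$$h(X_j)\ge s-n-A_3\ell\quad\text{for }s\le j\le\tau.\tag{6.7}$$

Suppose $s>n+1$. As $s-1$ is not an alarm, there is a smallest positive record time $\rho$ alive at $s-1$. Any record time alive at $\rho-1$ is still alive at $s-1$, so no positive one is alive at $\rho-1$. Since $\rho-1$ is not an alarm, $\rho\le n+1$. Now $\rho$ is not a regeneration time, so during $[s,\tau]$ the walk goes below $h(X_\rho)\le n+1+\ell$. By (6.7),
$$s\le2n+1+(A_3+1)\ell.$$
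This also holds if $s\le n+1$. Finally, (6.2) and (6.6) give $\tau\le s+\ell+5A_2k_0\ell$. For small $\delta$ this is at most $4n$.

*Step 4. Counting.* By Step 3, every regular slab with length in $(4n,8n]$ contains a primary alarm $s$ at which $\mathcal O_s$ fails. By Step 2, the expected number of such alarms up to time $m$ is at most $\epsilon$ times the expected number of all primary alarms up to time $m$. Divide by $m$ and let $m\to\infty$. Step 1, the strong law for slabs and bounded convergence give the lemma. □

PROOF OF (i)⇒(iv). Take $\epsilon=2^{-9}$. For $\kappa\ge1$ let $\chi(x)=\min(x,\kappa\sqrt x)$. Then $\tau\chi(\tau)\le64n\chi(n)$ when $\tau\le8n$, and the dyadic sum $\sum_{n<\tau}\chi(n)$ is at most $4\chi(\tau)$. Lemmas 6.3 and 6.4 give
$$\hat E[\tau\chi(\tau)]\le C+64\sum_nn\chi(n)\hat P(4n<\tau\le8n)\le C'+\tfrac12\hat E[\tau\chi(\tau)],$$
with $C'$ independent of $\kappa$. The left side is finite by Lemma 6.2. Letting $\kappa\to\infty$ proves $\hat E\tau^2<\infty$. Hence $Y_1=Z_\tau+\tau v$ is square integrable, and $v=\hat EX_\tau/\hat E\tau$.

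It remains to bound the radius of a slab. Let $f(x)=h(x)\pm\eta x_i$, where $x_i$ is a coordinate and $\eta>0$ is so small that $f(v),f(w)>0$. The probability
$$c_f=P_0\big(h(X_j)\ge0\text{ and }f(X_j)\ge0\text{ for all }j\big)$$
is positive. Indeed, $\inf_jf(X_j)$ is finite under $\hat P$, so it suffices to start with enough steps $w$ and then regenerate.

When $f(X_j)$ first exceeds $Cn$, no site with $f\ge f(X_j)$ has been used. So with conditional probability $c_f$, neither $f$ nor $h$ ever goes below its current value. Since $\tau_{9n}\ge9n$,
$$c_f\hat P\Big(\max_{j\le9n}f(X_j)>Cn\Big)\le\hat P(f(Y_{9n})>Cn).$$
For large $C$ the events on the right are rare. As $h(X_j)\ge0$ under $\hat P$, the events $\{\max_{j\le9n}|X_j|>C'n\}$ are rare for some $C'$. By (6.3),
$$\sum_nn^2\hat P\Big(\tau\le8n,\ \max_{j\le\tau}|X_j|>2C'n\Big)<\infty.$$
Together with $\sum_nn^2\hat P(\tau>8n)<\infty$, this proves (M₂) and completes the proof of Theorem 2.1. □

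## APPENDIX

**A.1. Separating two paths.** The next lemma is the only place where the first half of (E) is used.

LEMMA A.1. *For each $z\in\mathbb G\setminus\mathbb Zw$ there are a site $x$ and bridges $\gamma,\tilde\gamma$ from $0$ to $x$ and $x+z$ with $\mathbb E[\pi(\gamma)\pi(\tilde\gamma)]>0$, such that every site of $[\gamma]\cup[\tilde\gamma]$ of height at least $h(x)\wedge h(x+z)$ lies in $(x+L)\cup(x+z+L)$.*

PROOF. Call two infinite paths from $0$ an *admissible pair* if they stay at nonnegative heights, all but finitely many of their steps equal $w$, and $\mathbb E[\pi(\gamma)\pi(\tilde\gamma)]>0$ for all initial segments $\gamma,\tilde\gamma$. The difference of their final rays is an element of $Q=\mathbb G/\mathbb Zw$, the *offset*. Write $\bar y$ for the class of $y$ in $Q$. Cutting a pair with offset $\bar z$ at high points $x$ and $x+z$ gives the required bridges. So we must show that the set $\mathcal C$ of nonzero offsets is all of $Q\setminus\{0\}$.

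First, $\mathcal C$ is nonempty. Take $y_1,y_2$ from (E) and $y\in\mathcal J\setminus\mathbb Rw$. Both paths begin with the same large number of steps $w$, continue as in the table, and then take steps $w$ forever. Up to exchanging $y_1$ and $y_2$, the cases are exhaustive.

| Case | First path | Second path |
|---|---|---|
| $y_1,y_2\notin\mathbb Rw$, $y_2-y_1\notin\mathbb Zw$ | $y_1$ | $y_2$ |
| $y_1,y_2\notin\mathbb Rw$, $y_2-y_1\in\{w,2w,\dots\}$ | $y_1,y_1$ | $y_2$ |
| $y_1\in\mathbb Rw$, $y_2\notin\mathbb Rw$, $h(y_1)>0$ | $y_1$ | $y_2$ |
| $y_1\in\mathbb Rw$, $y_2\notin\mathbb Rw$, $h(y_1)<0$ | $y_2,y_1,y_2,y_2$ | $y_2,y_2$ |
| $y_1,y_2\in\mathbb Rw$, $h(y_1)<h(y_2)$ | $y,y_1,y,y$ | $y,y_2,y$ |

In each case the paths are self-avoiding, agree until they split by the steps $y_1$ and $y_2$, and never meet again. So the pair is admissible with nonzero offset.

Exchanging the paths shows that $\mathcal C=-\mathcal C$. Let $\Sigma=\{\pm\bar y:y\in\mathcal J\}\setminus\{0\}$. If $q\in\mathcal C$, $s\in\Sigma$ and $q+s\ne0$, then $q+s\in\mathcal C$. To see this, insert the corresponding step far out on one of the paths. The new final ray is disjoint from everything else.

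Since $\Sigma$ generates $Q$, each nonzero element is joined to an element of $\Sigma$ by such moves. Two elements $s,s'\in\Sigma$ are either opposite or joined through $s+s'$. Hence $\mathcal C=Q\setminus\{0\}$. □

**A.2. A Green function estimate.**

LEMMA A.2. *For $1/2\le s<1$ and $z\in\mathbb G$, the function $\Gamma$ in the proof of Lemma 5.1 satisfies*
$$\Gamma(0)\le Cg(1/(1-s)),\qquad\Gamma(0)-\Gamma(z)\le C|z|.$$

PROOF. The support of $Y_1$ generates $\mathbb G$. Indeed, it contains $w$. For $y\in\mathcal J\setminus\mathbb Zw$, many steps $w$, then $y$, then many steps $w$ form a self-avoiding bridge, which has positive weight.

Identify $\mathbb G$ with $\mathbb Z^{d_0}$. Let $\varphi$ be the characteristic function of $Y_1$, and $\mu=\hat EY_1\ne0$. On $[-\pi,\pi]^{d_0}$ we have $\operatorname{Re}(1-\varphi(\theta))\ge c|\theta|^2$ and $|\operatorname{Im}\varphi(\theta)-\theta\cdot\mu|\le C|\theta|^2$. Therefore
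$$|1-s\varphi(\theta)|\ge c(1-s+|\theta|^2+|\theta\cdot\mu|).$$
By Fourier inversion,
$$\Gamma(z)=(2\pi)^{-d_0}\int\frac{\cos(\theta\cdot z)}{|1-s\varphi(\theta)|^2}\,d\theta.$$
Integrating first in direction $\mu$, the integral of $|1-s\varphi|^{-2}$ over $\rho/2<|\theta|\le\rho$ is at most $C\rho^{d_0-1}/(1-s+\rho^2)$. Summing over dyadic $\rho\le C$ gives the first bound. Since $d_0\ge2$, it also gives
$$\Gamma(0)-\Gamma(z)\le C\sum_\rho\rho^{-1}\min(1,\rho^2|z|^2)\le C|z|.\qquad□$$

**A.3. Test functions.** For $\xi\in C([0,\infty),\mathbb R^d)$, $s\ge0$ and $x\in\mathbb R^d$, let
$$d_{s,x}(\xi)=1\wedge\inf_{r\ge0}\big(|r-s|+|\xi(r)-x|\big).$$

LEMMA A.3. *The finite products of the functions $d_{s,x}$, with $(s,x)$ rational, determine weak convergence on $C([0,\infty),\mathbb R^d)$. Each product is bounded and continuous, depends on a bounded time interval, and is Lipschitz for the Hausdorff distance between graphs.*

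PROOF. The second statement is clear. For the first, suppose $d_{s,x}(\xi_m)\to d_{s,x}(\xi)$ for all rational $(s,x)$, and hence for all $(s,x)$. If $\xi_m$ does not converge to $\xi$ locally uniformly, then along a subsequence there are $s_m\to s$ with $|\xi_m(s_m)-\xi(s)|\ge\epsilon>0$. Since $d_{s,\xi(s)}(\xi_m)\to0$, there are also $s'_m\to s$ with $\xi_m(s'_m)\to\xi(s)$. By continuity, $|\xi_m(r_m)-\xi(s)|=\epsilon$ for some $r_m\to s$. A limit point $x$ of $\xi_m(r_m)$ then has $d_{s,x}(\xi)=0$ and $x\ne\xi(s)$, which is impossible.

So these functions embed the path space homeomorphically in $[0,1]^{\mathbb N}$, where monomials determine weak convergence. □
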